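\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\eps{{\varepsilon}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\B{\mathbb{B}}
\def\bN{\mathbf{N}}
\def\bi{\mathbf{i}}
\def\bj{\mathbf{j}}
\def\bk{\mathbf{k}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\fn{\mathfrak{n}}
\def\fl{\mathfrak{l}}
\def\tH{{\tilde H}}
\def\GK{\sigma^2_{\mathrm{GK}}}
\def\lam{\langle\lambda\rangle}
\def\d{\,\mathrm{d}}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
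\newtheorem{remark}[definition]{Remark}

\title[Rapid mixing without the central limit theorem]
{Rapid mixing without the central limit theorem for generalized $T,T^{-1}$ transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a real analytic, volume preserving, partially hyperbolic Bernoulli diffeomorphism of a closed five dimensional manifold for which the correlations of all smooth observables decay faster than any power of time, and yet the ergodic sums of a generic smooth observable are not asymptotically normal under any normalization or along any subsequence. A second example, with the same mixing properties, satisfies the central limit theorem, but its limit variance is generically smaller than the Green--Kubo sum. Both are generalized $T,T^{-1}$ transformations with a Heisenberg nilflow in the fiber. They are obtained from a limit theorem for cocycles with nonzero drift which is valid for every ergodic flow in the fiber.
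\end{abstract}

\maketitle

\section{Introduction}

Dolgopyat, Dong, Kanigowski and N\'andori showed in \cite{DDKN3} that smooth generalized $T,T^{-1}$ transformations with zero drift can obey the laws of Kesten--Spitzer and Bolthausen in place of the classical central limit theorem (CLT). For those maps the anomaly is already visible in the correlations, which are not summable. Here we find generalized $T,T^{-1}$ transformations whose correlations decay faster than any power and which still violate the CLT. For superpolynomial decay, this gives a negative answer to the question whether fast decay of correlations alone implies the CLT (see \cite{St10}).

\subsection{Results}

Let $F$ be a $C^\infty$ diffeomorphism of a closed manifold preserving a probability measure $\zeta$. We write $C_0^\infty$ for the space of real smooth functions of zero mean and put
$$S_N=S_N(H)=\sum_{n=0}^{N-1}H\circ F^n .$$

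\begin{definition}
$F$ is {\em rapidly mixing} if for every $q$ there are $r$ and $C$ such that
$$|\zeta(H'\cdot H\circ F^n)|\leq C n^{-q}\|H\|_{C^r}\|H'\|_{C^r}
\quad\text{for all } H,H'\in C_0^\infty,\ n\geq 1.$$
It has {\em stretched exponential mixing on analytic functions} if there is $\beta>0$ such that for all real analytic $H,H'\in C^\infty_0$ the left hand side is $O(e^{-cn^\beta})$, with $c=c(H,H')>0$.
\end{definition}

For a rapidly mixing map the Green--Kubo series converges absolutely and gives the growth of the variance:
$$\GK(H):=\sum_{n\in\Z}\zeta(H\cdot H\circ F^n)=\lim_{N\to\infty}\frac{\zeta(S_N^2)}{N}.$$
We say that $F$ satisfies the {\em classical CLT} if, for every $H\in C_0^\infty$, $S_N/\sqrt N$ converges in law to a centered normal variable, possibly of zero variance.

\begin{theorem}
\label{ThNoCLT}
There is a real analytic, volume preserving, partially hyperbolic diffeomorphism $F$ of a closed manifold of dimension five with the following properties.

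(a) $F$ is Bernoulli, is rapidly mixing, and has stretched exponential mixing on analytic functions.

(b) There is a closed subspace $\cK\subset C_0^\infty$ of infinite codimension such that for $H\in C_0^\infty\setminus\cK$ there are no sequences $N_j\to\infty$, $a_j\in\R$, $b_j>0$ for which $(S_{N_j}-a_j)/b_j$ converges in law to a standard normal variable.

(c) There is a real analytic $H\in C_0^\infty$, whose correlations with every real analytic function decay exponentially, such that
$$\GK(H)>0\qquad\text{and}\qquad \sup|S_N|\leq C\sqrt N\quad\text{for all } N.$$
\end{theorem}

Even when a rapidly mixing map does satisfy the CLT, its correlations need not determine the limit.

\begin{theorem}
\label{ThGK}
There is a real analytic, volume preserving, partially hyperbolic diffeomorphism of a closed manifold of dimension seven which has property (a) of Theorem \ref{ThNoCLT} and satisfies the classical CLT with a limit variance $\sigma^2(\cdot)\not\equiv0$, but
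$$\sigma^2(H)<\GK(H)$$
for all $H\in C_0^\infty$ outside a closed subspace of infinite codimension. For some real analytic $H$ we have $\sigma^2(H)=0<\GK(H)$.
\end{theorem}

These examples come from two general results. From now on $f$ is a topologically mixing $C^\infty$ Anosov diffeomorphism of a closed manifold $X$, and $\mu$ is the Gibbs measure of a H\"older potential. Further, $G_t$ is a smooth flow on a closed manifold $Y$ preserving a probability measure $\nu$, and $\tau:X\to\R$ is smooth. The generalized $T,T^{-1}$ transformation with these data is
\begin{equation}
\label{DefF}
F(x,y)=(fx,G_{\tau(x)}y),\qquad \zeta=\mu\times\nu .
\end{equation}
We use the notation
$$\tau_N=\sum_{n=0}^{N-1}\tau\circ f^n,\qquad
\tH(y)=\int H(x,y)\d\mu(x),\qquad
I_T(\phi)=\int_0^T\phi\circ G_t\d t .$$
A vector $\alpha\in\R^k$ is {\em Diophantine} if there are $c,\kappa>0$ such that $|\langle m,\alpha\rangle|\geq c|m|^{-\kappa}$ for all $m\in\Z^k\setminus\{0\}$.

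\begin{definition}
$\tau$ is {\em admissible} if $\mu(\tau)=1$ and there are three periodic orbits of $f$ on which $\tau$ has averages $\bar\tau_0,\bar\tau_1,\bar\tau_2$ such that $(\bar\tau_1-\bar\tau_0,\bar\tau_2-\bar\tau_0)$ is Diophantine.
\end{definition}

Any nonzero drift can be made equal to $1$ by rescaling the time of the flow. Our basic example is $X=\T^2$ with Lebesgue measure and
\begin{equation}
\label{Base}
f=\begin{pmatrix}5&2\\2&1\end{pmatrix},\qquad
\tau(x)=1+\cos 2\pi x_1+\sqrt2\cos2\pi x_2 .
\end{equation}
It is admissible, because the fixed points $(0,0)$, $(\frac12,0)$, $(0,\frac12)$ give the vector $(-2,-2\sqrt2)$.

\begin{theorem}
\label{ThDrift}
Suppose that $\tau$ is admissible and $G_t$ is ergodic. Then $F$ is mixing, and for every $H\in C_0^\infty$ there is $\sigma^2=\sigma^2(H)\geq0$ such that, as $N\to\infty$,
\begin{equation}
\label{CharFn}
\zeta\left(e^{i\xi S_N/\sqrt N}\right)-e^{-\sigma^2\xi^2/2}\,\nu\left(e^{i\xi I_N(\tH)/\sqrt N}\right)\to0
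\quad\text{for each }\xi\in\R,
\end{equation}
\begin{equation}
\label{Pyth}
\|S_N\|_{L^2}=\left(N\sigma^2+\|I_N(\tH)\|_{L^2}^2\right)^{1/2}+o(\sqrt N).
\end{equation}
\end{theorem}

Thus, along any subsequence, the limit laws of $S_N/\sqrt N$ are exactly those of the fiber flow convolved with a fixed Gaussian. The fiber is not assumed to be mixing.

A {\em nilflow} is the left action of a one parameter subgroup on $Y=\bN/\Gamma$, where $\bN$ is a connected, simply connected nilpotent Lie group, $\Gamma$ is a lattice, and $\nu$ is the Haar probability measure. We call it {\em Diophantine} if the linear flow which it induces on the torus $\bN/[\bN,\bN]\Gamma$ has a Diophantine frequency vector.

Given a nondegenerate alternating form $\omega$ on $\R^{2d}$, the Heisenberg group is $\R^{2d}\times\R$ with the product
$$(v,z)(v',z')=\left(v+v',\,z+z'+\tfrac12\omega(v,v')\right).$$
For a lattice $\Gamma$ in this group we choose coordinates in which $\Gamma$ projects onto $\Z^{2d}$ and meets the center in $\{0\}\times\Z$. Then $\omega$ is integral on $\Z^{2d}$. Up to conjugation by a translation, the nilflow with frequency $\alpha\neq0$ is $G_ty=(t\alpha,0)y$. Fix $\alpha'$ with $\omega(\alpha,\alpha')=1$, let $E$ be the $\omega$-orthogonal complement of $\{\alpha,\alpha'\}$, and set
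$$|s\alpha+s'\alpha'+w|_T=\max\left(|s|/T,\ T|s'|,\ |w|\right)\quad(w\in E),
\qquad \eta(T)=\min_{\ell\in\Z^{2d}\setminus\{0\}}|\ell|_T .$$

\begin{definition}
A Heisenberg nilflow has {\em bounded type} if $\inf_{T\geq1}\eta(T)>0$. It is {\em singular} if $\eta(T)\to0$ as $T\to\infty$.
\end{definition}

\begin{theorem}
\label{ThNil}
Suppose that $\tau$ is admissible and $G_t$ is a Diophantine nilflow.

(a) $F$ is Bernoulli and rapidly mixing. If $X$ is a real analytic manifold, then $F$ has stretched exponential mixing on analytic functions.

(b) $F$ satisfies the classical CLT with variance $\GK$ if and only if $Y$ is a torus.

(c) If $G_t$ is a Heisenberg nilflow, then $F$ satisfies the classical CLT if and only if $G_t$ is singular.
\end{theorem}

\begin{remark}
The map in Theorem \ref{ThNoCLT} is explicit. Its base is \eqref{Base}, and its fiber is the Heisenberg nilflow with
\begin{equation}
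\label{Fiber}
d=1,\qquad \omega(v,v')=2(v_1v_2'-v_2v_1'),\qquad \Gamma=\Z^2\times\Z,\qquad \alpha=(1,\sqrt2).
\end{equation}
By part (c) of that theorem, it also violates the law of the iterated logarithm with the Green--Kubo variance.
\end{remark}

Finally we return to zero drift. The limit in the one dimensional theorem of \cite{DDKN3} is nondegenerate whenever the Green--Kubo variance of the fiber is positive. In the discrete version of that theorem, this is no longer true if the fiber is only rapidly mixing.

\begin{corollary}
\label{CrKS}
Let $F$ be the map from Theorem \ref{ThGK} and let $\sigma^2(H)=0<\GK(H)$. Let $p$ have distribution $\zeta$, let $(s_n)$ be an independent simple random walk on $\Z$, and put $R_N=\sum_{n=0}^{N-1}H(F^{s_n}p)$. Then
$$\E R_N^2\sim\frac{4\sqrt2}{3\sqrt\pi}\,\GK(H)\,N^{3/2},
\qquad\text{but}\qquad \frac{R_N}{N^{3/4}}\to0\quad\text{in probability.}$$
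\end{corollary}

\subsection{Discussion}

Stenlund \cite{St10} states as an open problem whether fast decay of correlations in a dynamical system suffices for the CLT, and notes the lack of counterexamples. The problem also belongs to the program of \cite{DDKN2} on the logical relations between statistical properties of smooth systems.

For a single stationary sequence, counterexamples are classical \cite{Her83, Jan88}, and the theta sums of Hardy and Littlewood \cite{HL14} provide another. For a smooth system the hypothesis is much stronger, since it applies to all smooth functions, including all functions of finitely many iterates. The smooth mixing systems without the classical CLT that we know of have nonsummable correlations. This is the case for horocycle flows \cite{FF03} and for the smooth versions \cite{LB06, DDKN3} of the random walks in random scenery of \cite{KS79, Bol89}.

The usual proofs of the CLT require more than bounds on pair correlations of smooth functions. They use multiple mixing \cite{BG20}, equidistribution of unstable leaves \cite{D04}, or estimates in which one observable is only bounded \cite{MT02}. For example, the CLT for rapidly mixing random walks on nilmanifolds in \cite{DDK25} is deduced from decay of the Markov operator in the uniform norm. Theorems \ref{ThNoCLT} and \ref{ThGK} show that rapid mixing cannot replace such hypotheses, even for analytic partially hyperbolic maps. Our examples are not exponentially mixing: on a fixed space $C^r$ their rate is only polynomial. For a recent positive result under exponential mixing see \cite{EM26}.

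The mechanism is as follows. A nilflow fails to mix only because of its eigenfunctions. The map $F^n$ runs the flow for a random time $\tau_n$, whose fluctuations of order $\sqrt n$ average out the eigenvalues. The same fluctuations are negligible in an ergodic integral of length $n$. So $F$ mixes rapidly, while its ergodic sums retain the arithmetic structure of theta sums.

Several ingredients are adapted from earlier work. The estimate for large frequencies in Section \ref{ScTwist} follows the method of Dolgopyat \cite{D98}, and the martingale in Section \ref{ScDrift} is built by Gordin's method \cite{Gor69}. Rapid mixing for toral fibers is studied in \cite{D02, DDKN1}. Lemma \ref{LmNil} quantifies the commutator argument behind the Lebesgue spectrum of nilflows \cite{AGH63}. The rescaled Sobolev inequality in Section \ref{ScHeis} is the method of Flaminio and Forni \cite{FF06}, who proved Proposition \ref{PrHeis}(b) for $d=1$; see also \cite{CF15}. For $d=1$ the subsequential limit laws of the fiber are described in \cite{GM14, FK20}, and \cite{GM14} shows that they degenerate along excursions to the cusp. Lemma \ref{LmDir} is a variant of Khintchine's construction of singular vectors.

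\section{Twisted transfer operators}
\label{ScTwist}

We first recall some facts from \cite{Bow75} and \cite[Chapters 1--4 and Appendix III]{PP90}. The map $f$ is a H\"older, finite-to-one factor of a mixing two sided subshift of finite type $\Omega$, and the factor map is an isomorphism between a Gibbs measure and $\mu$. We lift $f$, $\mu$ and all functions to $\Omega$ without changing the notation. Periodic points lift to periodic points. For $0<\theta<1$ let
$$|w|_\theta=\sup_{n\geq0}\theta^{-n}\sup\{|w(x)-w(x')|:\ x_i=x_i'\text{ for }|i|<n\},
\qquad\|w\|_\theta=\sup|w|+|w|_\theta .$$
A function is {\em one sided} if it depends only on $(x_i)_{i\geq0}$. We have
\begin{equation}
\label{Sinai}
\tau=\tau^++u\circ f-u,
\end{equation}
where $u$ and $\tau^+$ are H\"older and $\tau^+$ is one sided. The transfer operator of the one sided shift with respect to $\mu$ is $\cL w(x)=\sum_{fx'=x}g(x')w(x')$, where $g\geq g_0>0$ is H\"older and $\cL1=1$.

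Fix $\theta$ so close to $1$ that $u,\tau^+,\ln g$ have finite $\|\cdot\|_{\theta^3}$ norm and $\|A\|_{\theta^3}\leq C\|A\|_{C^1}$ for $A\in C^1(X)$. Let $\B$ be the space of complex one sided functions with $\|w\|_\theta<\infty$. For $\lambda\in\R$ put
$$\lam=2+|\lambda|,\qquad U_\lambda w=e^{i\lambda\tau^+}w\circ f,\qquad P_\lambda w=\cL(e^{-i\lambda\tau^+}w).$$
The operator $U_\lambda$ is unitary on $L^2(\Omega,\mu)$. Its restriction to one sided functions has adjoint $P_\lambda$, and $P_\lambda U_\lambda=1$. There is $C_0$ such that for $w\in\B$
\begin{equation}
\label{LY}
\sup|P_\lambda^nw|\leq\sup|w|,\qquad |P_\lambda^nw|_\theta\leq C_0\lam\sup|w|+\theta^n|w|_\theta .
\end{equation}
By perturbation theory there are $\lambda_0>0$ and $\theta_1<1$ such that for $|\lambda|\leq\lambda_0$, in the operator norm of $\B$,
\begin{equation}
\label{Pert}
P_\lambda^n=z_\lambda^n\Pi_\lambda+O(\theta_1^n),\qquad \Pi_\lambda=\mu(\cdot)1+O(|\lambda|),\qquad
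z_\lambda=e^{-i\lambda-\varsigma^2\lambda^2/2+O(|\lambda|^3)}.
\end{equation}
Here we used $\mu(\tau)=1$. The asymptotic variance $\varsigma^2$ of $\tau$ is positive, since an admissible cocycle is not cohomologous to a constant.

To pass from two sided to one sided functions, write $A=\sum_{j\geq0}A_j$, where $A_0+\dots+A_j$ is the conditional expectation of $A$ given $x_{-j},\dots,x_j$. Then
\begin{equation}
\label{Pieces}
\sup|A_j|\leq\theta^{3j}\|A\|_{\theta^3},\qquad
U_\lambda^jA_j\in\B,\qquad \|U_\lambda^jA_j\|_\theta\leq C\lam\theta^j\|A\|_{\theta^3}.
\end{equation}
Indeed, $A_j\circ f^j$ depends only on $x_0,\dots,x_{2j}$, so $|A_j\circ f^j|_\theta\leq2\theta^{-2j}\sup|A_j|$, while $|e^{i\lambda\tau_j^+}|_\theta\leq C|\lambda|\theta^{-j}$.

\begin{proposition}
\label{PrTwist}
Let $\tau$ be admissible. There are $C,c>0$ and an integer $b\geq 2$ such that, with $\Delta(\lambda)=c\lambda^2\lam^{-b}$, the following holds for all $\lambda\in\R$ and $n\geq0$.

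(a) $\|P_\lambda^nw\|_\theta\leq C\lam e^{-n\Delta(\lambda)}\|w\|_\theta$ for $w\in\B$.

(b) If $w\in\B$ and $|\mu(w)|\leq K|\lambda|$, then $\sum_{n\geq0}P_\lambda^nw$ converges in $\B$, and its norm is at most $C\lam^{b+1}(\|w\|_\theta+K)$.

(c) For $A,A'\in C^1(X)$,
$$\left|\mu\left(e^{i\lambda\tau_n}\,(A\circ f^n)\,\overline{A'}\right)\right|\leq
C\lam^5e^{-n\Delta(\lambda)/2}\|A\|_{C^1}\|A'\|_{C^1}.$$
\end{proposition}

\begin{proof}
(a) For $|\lambda|\leq\lambda_0$ this follows from \eqref{Pert}, after decreasing $\lambda_0$. Let $|\lambda|\geq\lambda_0$. Represent the three periodic orbits by words $o_0,o_1,o_2$ of a common length $p$, and put $\delta_i=\bar\tau_i-\bar\tau_0$. Then
\begin{equation}
\label{Dioph}
\max_{i=1,2}\left|e^{i\lambda p\delta_i}-1\right|\geq c_1\lam^{-\kappa}.
\end{equation}
To see this write $\lambda p\delta_i/2\pi=k_i+\eps_i$ with $k_i\in\Z$ and $|\eps_i|\leq\frac12$. If $k=0$, then $\max|\eps_i|$ is bounded below because $|\lambda|\geq\lambda_0$. Otherwise $|\eps_2\delta_1-\eps_1\delta_2|=|k_2\delta_1-k_1\delta_2|\geq c|k|^{-\kappa}$, and $|k|\leq C\lam$.

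Let $q$ be such that any two symbols can be joined by inserting a word of length $q$. Put $\eps=\lam^{-a}$, where $a$ is a large constant, and let $M$ be the least integer with $2C_0\lam\theta^M\leq\eps$. Set
$$n_1=(2M+1)p+2q=O(\ln\lam),\qquad \delta=\eps^2g_0^{n_1},$$
so that $\delta\geq\lam^{-b_1}$ for a constant $b_1$. We use the norm $\|w\|_*=\max\left(\sup|w|,|w|_\theta/(2C_0\lam)\right)$ and claim that
\begin{equation}
\label{Cancel}
\sup|P_\lambda^{n_1}w|\leq1-\delta\quad\text{whenever }\|w\|_*\leq1 .
\end{equation}
Otherwise, after multiplying $w$ by a constant of modulus one, $P_\lambda^{n_1}w(x_*)>1-\delta$ for some $x_*$. This value is a convex combination, with weights at least $g_0^{n_1}$, of the numbers $e^{-i\lambda\tau^+_{n_1}(x)}w(x)$, where $f^{n_1}x=x_*$. They lie in the unit disc, so each has real part at least $1-\eps^2$. Hence
\begin{equation}
\label{Aligned}
\left|w(x)-e^{i\lambda\tau^+_{n_1}(x)}\right|\leq2\eps\quad\text{whenever } f^{n_1}x=x_* .
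\end{equation}
Fix $i\in\{1,2\}$ and choose connecting words $\iota,\iota'$ of length $q$ so that the sequences
$$\hat x=o_0^M\,\iota\,o_i^M\,\iota'\,x_*,\qquad x=o_0^{M+1}\,\iota\,o_i^M\,\iota'\,x_*,\qquad x'=o_0^M\,\iota\,o_i^{M+1}\,\iota'\,x_*$$
are allowed. Each of $x,x'$ is obtained from $\hat x$ by inserting one period in front of a run of $M$ such periods. The insertion changes the sum of the earlier terms of the ergodic sum by $O(\theta^M)$, and it does not change the later terms. Therefore
$$\tau^+_{n_1}(x)=\tau^+_{n_1-p}(\hat x)+p\bar\tau_0+O(\theta^M),\qquad
\tau^+_{n_1}(x')=\tau^+_{n_1-p}(\hat x)+p\bar\tau_i+O(\theta^M).$$
Also $|w(x)-w(x')|\leq\eps$, since $x$ and $x'$ share their first $M$ symbols. Now \eqref{Aligned} gives $|e^{i\lambda p\delta_i}-1|\leq C\eps$ for both $i$, with $C$ independent of $a$ and $\lambda$. For large $a$ this contradicts \eqref{Dioph}, which proves \eqref{Cancel}.

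By \eqref{LY}, $\|P_\lambda^j\|_*\leq\frac32$ for all $j$. If $\theta^{n_2}\leq\frac16$, then \eqref{LY} and \eqref{Cancel} give $\|P_\lambda^{n_1+n_2}\|_*\leq\max(1-\delta,\frac34)$. We iterate this bound and return to $\|\cdot\|_\theta$ at the cost of a factor $C\lam$. This yields (a).

(b) For $|\lambda|\geq\lambda_0$ sum the bound in (a). For $0<|\lambda|\leq\lambda_0$, by \eqref{Pert} the sum equals $(1-z_\lambda)^{-1}\Pi_\lambda w+O(\|w\|_\theta)$, where $|1-z_\lambda|\geq c|\lambda|$ and $\|\Pi_\lambda w\|_\theta\leq C|\lambda|(K+\|w\|_\theta)$. For $\lambda=0$ we have $\Pi_0w=0$.

(c) Let $B=e^{i\lambda u}A$ and $B'=e^{i\lambda u}A'$, so that $\|B\|_{\theta^3}\leq C\lam\|A\|_{C^1}$ and likewise for $B'$. By \eqref{Sinai} the integral equals
$$\langle U_\lambda^nB,B'\rangle=\sum_{j,k\geq0}\left\langle U_\lambda^{n+k-j}\,U_\lambda^jB_j,\ U_\lambda^kB_k'\right\rangle .$$
For $j\leq n/2$ we move $U_\lambda^{n+k-j}$ to the right as $P_\lambda^{n+k-j}$ and apply (a) and \eqref{Pieces}. By the first bound in \eqref{Pieces}, the terms with $j>n/2$ add up to at most $C\lam^2\theta^n\|A\|_{C^1}\|A'\|_{C^1}$. After decreasing $c$ we obtain (c).
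\end{proof}

\section{Arbitrary ergodic fibers}
\label{ScDrift}

\subsection{Reduction to a martingale decomposition}
This section contains the proof of Theorem \ref{ThDrift}. By \eqref{Sinai}, the measure preserving map $(x,y)\mapsto(x,G_{-u(x)}y)$ transforms $F$ and $H$ into
$$F_+(x,y)=(fx,G_{\tau^+(x)}y),\qquad H_+(x,y)=H(x,G_{u(x)}y).$$
Let $\cF_0$ be the $\sigma$-algebra generated by $(x_i)_{i\geq0}$ and $y$, and let $\cF_n=F_+^{-n}\cF_0$. These $\sigma$-algebras decrease because $\tau^+$ is one sided.

\begin{proposition}
\label{PrMart}
For each $H\in C_0^\infty$ there are real $M,Q\in L^2(\zeta)$ such that $M$ is $\cF_0$ measurable, $\E(M|\cF_1)=0$, and
$$H_+(x,y)=I_{\tau^+(x)}(\tH)(y)+M(x,y)+Q(F_+(x,y))-Q(x,y).$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{ThDrift} assuming Proposition \ref{PrMart}]
For product observables the spectral theorem gives
$$\langle(AB)\circ F^n,A'B'\rangle=\int_\R\mu\left(e^{i\lambda\tau_n}(A\circ f^n)\overline{A'}\right)\d m_{B,B'}(\lambda),$$
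where $m_{B,B'}$ is the spectral measure of $B,B'\in L^2(\nu)$ for the flow. The integrand is bounded. It tends to $0$ for $\lambda\neq0$ by Proposition \ref{PrTwist}(c), and to $\mu(A)\mu(\overline{A'})$ for $\lambda=0$. Ergodicity of the flow gives $m_{B,B'}(\{0\})=\nu(B)\nu(\overline{B'})$. Hence $F$ is mixing.

Let $y_N=G_{\tau_N^+(x)}y$ and
$$M_N=\sum_{n=0}^{N-1}M\circ F_+^n,\qquad Z_N=\int_{-N}^0\tH(G_ty_N)\d t,\qquad\sigma^2=\zeta(M^2).$$
The variable $Z_N$ is $\cF_N$ measurable and has the same law as $I_N(\tH)$. The ergodic sum of the first term in Proposition \ref{PrMart} is $\int_{-\tau_N^+}^0\tH(G_ty_N)\d t$. For fixed $x$, its distance from $Z_N$ in $L^2(\nu)$ equals $\|I_{|\tau_N^+(x)-N|}(\tH)\|_{L^2}$. Since $\nu(\tH)=0$, the mean ergodic theorem bounds this by $\eps|\tau_N^+(x)-N|+C_\eps$ for every $\eps>0$. As $\|\tau_N^+-N\|_{L^2}=O(\sqrt N)$, we obtain
\begin{equation}
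\label{Split}
\Big\|\sum_{n=0}^{N-1}H_+\circ F_+^n-Z_N-M_N\Big\|_{L^2}=o(\sqrt N).
\end{equation}
We have $\E(M_N|\cF_N)=0$ and $\zeta(M_N^2)=N\sigma^2$, so \eqref{Pyth} follows.

For \eqref{CharFn} it remains to show that
\begin{equation}
\label{CondCLT}
\E\left(e^{i\xi M_N/\sqrt N}\,\big|\,\cF_N\right)-e^{-\sigma^2\xi^2/2}\to0\quad\text{in probability.}
\end{equation}
Let $\delta>0$ and let $E_N\in\cF_N$ have measure at least $\delta$. Under $\zeta(\cdot|E_N)$ the variables $N^{-1/2}M\circ F_+^{N-k}$, $1\leq k\leq N$, form a martingale difference array for the filtration $(\cF_{N-k})_k$. The density of $\zeta(\cdot|E_N)$ is at most $1/\delta$. Hence the Lindeberg condition follows from $M\in L^2$, and by the ergodic theorem the sum of the conditional variances,
$$\frac1N\sum_{n=0}^{N-1}\E(M^2|\cF_1)\circ F_+^n,$$
tends to $\sigma^2$ in probability. By the martingale CLT \cite[Chapter 3]{HH80}, the average over $E_N$ of the left hand side of \eqref{CondCLT} tends to zero. The same holds along any subsequence. Applying this to the sets where the real or imaginary part of the left hand side is larger than $\delta$ or smaller than $-\delta$, we get \eqref{CondCLT}.
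\end{proof}

\subsection{Proof of Proposition \ref{PrMart}}
For any prescribed $r$, a smooth function on $X\times Y$ can be written as $\sum_kA_k(x)B_k(y)$ with $\sum_k\|A_k\|_{C^r}\|B_k\|_{C^r}<\infty$, see \cite[Lemma 3.3]{DDKN1}. It therefore suffices to treat $H=A(x)B(y)$, with no condition on the mean, and to find $M,Q$ with $L^2$ norms at most $C\|A\|_{C^1}\|B\|_{C^{b+3}}$. At the end we sum over $k$ and take real parts. We may assume $\|A\|_{C^1}=1$.

We first solve the problem at a single frequency. Let $a_\lambda=e^{i\lambda u}A$, decompose $a_\lambda=\sum_ja_{\lambda,j}$ as in \eqref{Pieces}, and put
$$w_\lambda=\sum_{j\geq0}U_\lambda^ja_{\lambda,j}-\mu(A)\int_0^{\tau^+}e^{i\lambda t}\d t,
\qquad k_\lambda=\sum_{j\geq0}\ \sum_{0\leq l<j}U_\lambda^la_{\lambda,j}.$$
By \eqref{Pieces} we have $w_\lambda\in\B$, $\|w_\lambda\|_\theta\leq C\lam^2$ and $\sup|k_\lambda|\leq C\lam$. Moreover,
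$$|\mu(U_\lambda^ja_{\lambda,j})-\mu(a_{\lambda,j})|\leq C|\lambda|\lam\, j\theta^{3j},$$
$$\mu(a_\lambda)=\mu(A)+O(|\lambda|),\qquad
\mu\Big(\int_0^{\tau^+}e^{i\lambda t}\d t\Big)=1+O(|\lambda|).$$
Thus $|\mu(w_\lambda)|\leq C|\lambda|\lam$. By Proposition \ref{PrTwist}(b), $h_\lambda=\sum_{n\geq0}P_\lambda^nw_\lambda$ satisfies $\|h_\lambda\|_\theta\leq C\lam^{b+3}$ for all $\lambda$, including those near zero. Let $m_\lambda=h_\lambda-U_\lambda P_\lambda h_\lambda$. Then $P_\lambda m_\lambda=0$, and since $w_\lambda=h_\lambda-P_\lambda h_\lambda$,
\begin{equation}
\label{Symbol}
a_\lambda=\mu(A)\int_0^{\tau^+}e^{i\lambda t}\d t+m_\lambda+(U_\lambda-1)(P_\lambda h_\lambda-k_\lambda).
\end{equation}
All these functions are Borel in $(x,\lambda)$.

Let $\cD$ be the self-adjoint generator of the flow, so that $\phi\circ G_t=e^{it\cD}\phi$ for $\phi\in L^2(\nu)$. If $v(x,\lambda)$ is Borel and $|v|\leq K\lam^{b+3}$, define $[v]\in L^2(\zeta)$ by $[v](x,\cdot)=v(x,\cD)B$. Then
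$$\|[v]\|_{L^2}\leq CK\|B\|_{C^{b+3}},\qquad [U_\lambda v]=[v]\circ F_+ .$$
We apply this operation to \eqref{Symbol}. The left hand side becomes $H_+$, and the first term on the right becomes $I_{\tau^+}(\tH)$ because $\tH=\mu(A)B$. This gives the required identity and bounds with $M=[m_\lambda]$ and $Q=[P_\lambda h_\lambda-k_\lambda]$. The function $M$ is $\cF_0$ measurable since $m_\lambda$ is one sided. Finally, $\E(M|\cF_1)$ is the composition with $F_+$ of
$$\sum_{fx'=x}g(x')M(x',G_{-\tau^+(x')}y)=[P_\lambda m_\lambda](x,y)=0 .$$
This proves the proposition. \qed

\section{Rapid mixing for nilflow fibers}
\label{ScMix}

In this section we establish Theorem \ref{ThNil}(a). Let $\fn=\fn_1\supset\dots\supset\fn_s\neq0$ be the lower central series of the Lie algebra of $\bN$, with $\fn_{s+1}=0$, and let $V\in\fn$ generate the flow. The $\fn_j$ are rational for the rational structure defined by $\Gamma$. The torus $\exp\fn_s/(\Gamma\cap\exp\fn_s)$ acts freely on $Y$ and commutes with the flow, and the quotient is a nilmanifold of step $s-1$ \cite[Chapter 5]{CG90}. We identify the characters of this torus with a lattice of linear forms $m$ on $\fn_s$. Accordingly,
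$$L^2(\nu)=\bigoplus_m\cH_m,\qquad
\cH_m=\{\phi:\ \phi(\exp(Z)y)=e^{2\pi im(Z)}\phi(y)\text{ for }Z\in\fn_s\}.$$
These spaces are invariant under the flow. We denote the components of $\phi$ by $\phi_m$.

\begin{lemma}
\label{LmNil}
Let $s\geq2$ and let the nilflow be Diophantine. For every $q$ there are $r$ and $C$ such that for all smooth $\phi,\psi$ with $\phi_0=\psi_0=0$,
$$|\langle\phi\circ G_t,\psi\rangle|\leq C(1+|t|)^{-q}\|\phi\|_{C^r}\|\psi\|_{C^r}.$$
Suppose in addition that $\phi=H(x,\cdot)$ and $\psi=H'(x',\cdot)$, where $H,H'$ are real analytic. Then the left hand side is $O(e^{-c|t|^{1/(\kappa+1)}})$ uniformly in $x,x'$, where $\kappa$ is the Diophantine exponent. It is $O(e^{-c|t|})$ if $H$ or $H'$ has only finitely many nonzero components.
\end{lemma}

\begin{proof}
Fix a rational basis of $\fn_{s-1}$ and let $m\neq0$. Since $[\fn,\fn_{s-1}]=\fn_s$, this basis contains an element $W$ for which the linear form $m([\cdot,W])$ is nonzero. The form vanishes on $\fn_2$. On $\fn/\fn_2$ it is rational, with bounded denominators and with norm $O(|m|)$. So $c_m=2\pi m([V,W])$ satisfies $|c_m|\geq c|m|^{-\kappa}$.

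Because $[V,W]$ is central, $\exp(tV)\exp(hW)=\exp(th[V,W])\exp(hW)\exp(tV)$. The change of variables $y\mapsto\exp(hW)y$ therefore gives
\begin{equation}
\label{Comm}
e^{-ic_mth}\langle\phi_m\circ G_t,\psi_m\rangle=
\int\phi_m(\exp(hW)G_ty)\,\overline{\psi_m(\exp(hW)y)}\d\nu(y).
\end{equation}
Differentiating $q$ times at $h=0$ we get
$$|\langle\phi_m\circ G_t,\psi_m\rangle|\leq C|m|^{\kappa q}|t|^{-q}\|\phi_m\|_{C^q}\|\psi_m\|_{C^q}.$$
Since $\|\phi_m\|_{C^q}\leq C|m|^{q-r}\|\phi\|_{C^r}$, we can sum over $m$ if $r$ is large. This proves the first claim.

In the analytic case, compactness gives $\delta>0$ such that $H(x,\exp(hW)\exp(Z)y)$ extends holomorphically to $|h|<2\delta$, $|\operatorname{Im}Z|<2\delta$, with a bound independent of $x$, $y$ and $W$. Consequently $\phi_m(\exp(hW)y)=O(e^{-c|m|})$ for complex $|h|\leq\delta$. The same holds for the holomorphic extension of the second factor in \eqref{Comm}. Taking $h=\pm i\delta$ we obtain
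$$|\langle\phi_m\circ G_t,\psi_m\rangle|\leq C\exp\left(-c|m|-c|t||m|^{-\kappa}\right).$$
Summation over $m$ gives the other two claims.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThNil}(a)]
We prove the mixing estimates by induction on $s$. If $s=1$, then $G_ty=y+t\alpha$ on a torus. Writing $H=\sum_mH_m(x)e^{2\pi i\langle m,y\rangle}$, we have
$$\langle H\circ F^n,H'\rangle=\sum_m\mu\left(e^{2\pi i\langle m,\alpha\rangle\tau_n}(H_m\circ f^n)\overline{H'_m}\right).$$
The term $m=0$ is exponentially small, since $f$ mixes exponentially and $\mu(H_0)=0$. For $m\neq0$ we have $c|m|^{-\kappa}\leq|\langle m,\alpha\rangle|\leq C|m|$. So by Proposition \ref{PrTwist}(c) the other terms are bounded by
$$C\sum_{m\neq0}|m|^5\exp\left(-cn|m|^{-2\kappa-b}\right)\|H_m\|_{C^1}\|H'_m\|_{C^1}.$$
Using $e^{-t}\leq C_qt^{-q}$, we see that this is at most $Cn^{-q}\|H\|_{C^r}\|H'\|_{C^r}$ for large $r$. For analytic functions $\|H_m\|_{C^1}\leq Ce^{-c|m|}$, and the sum is $O(\exp(-cn^{1/(2\kappa+b+1)}))$.

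Let $s\geq2$. Averaging over the central torus is an orthogonal projection which commutes with $F$ and preserves smoothness and analyticity. The averages of $H$ and $H'$ are covered by the inductive hypothesis, so we may assume that they vanish. Now
\begin{equation}
\label{CorFiber}
\langle H\circ F^n,H'\rangle=\int\left\langle H(f^nx,\cdot)\circ G_{\tau_n(x)},\,H'(x,\cdot)\right\rangle\d\mu(x).
\end{equation}
The large deviation bound for Gibbs measures \cite{You90} gives $\mu(\tau_n\leq n/2)\leq Ce^{-cn}$. On the complement of this set we apply Lemma \ref{LmNil}. This completes the induction.

The map $(f,\mu)$ is Bernoulli \cite{Bow75}, and $F$ is obtained from it by $s$ successive torus extensions, all of which are mixing. Rudolph \cite{Rud78} proved that a weakly mixing compact group extension of a Bernoulli shift is Bernoulli. Applying this $s$ times, we conclude that $F$ is Bernoulli.
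\end{proof}

\section{Heisenberg fibers}
\label{ScHeis}

\subsection{Reduction to ergodic integrals}
For a Heisenberg manifold, the spaces $\cH_m$ are indexed by $m\in\Z$. We need the following information about the fiber.

\begin{proposition}
\label{PrHeis}
Let $G_t$ be a Diophantine Heisenberg nilflow.

(a) The limit $D(\phi)=\lim_{T\to\infty}T^{-1}\|I_T(\phi)\|_{L^2}^2$ exists and is a continuous quadratic form on $C_0^\infty(Y)$. There are real valued analytic functions $\phi^{(m)}\in\cH_m\oplus\cH_{-m}$, $m\geq1$, which are orthonormal for $D$.

(b) If the flow has bounded type, then $\sup_Y|I_T(\phi)|\leq C_\phi\sqrt{|T|}$ for all $\phi\in C_0^\infty(Y)$ and $T\in\R$.

(c) If the flow is singular, then $I_T(\phi)/\sqrt T\to0$ in probability for all $\phi\in C_0^\infty(Y)$.

(d) If the flow is not singular, then for some $\phi\in C_0^\infty(Y)$ the sequence $I_N(\phi)/\sqrt N$ does not converge to a normal law, degenerate or not.
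\end{proposition}

\begin{lemma}
\label{LmDir}
The nilflow \eqref{Fiber} is Diophantine and has bounded type. For $d=2$ there is a Heisenberg nilflow which is both Diophantine and singular.
\end{lemma}

We first deduce the main results from these two statements. By \eqref{Pyth} and property (a), for an admissible cocycle and a Diophantine Heisenberg fiber we have
\begin{equation}
\label{Defect}
\GK(H)=\sigma^2(H)+D(\tH).
\end{equation}
The set $\cK=\{H\in C_0^\infty:D(\tH)=0\}$ is the kernel of a continuous nonnegative quadratic form, so it is a closed subspace. It meets the span of the $\phi^{(m)}$ trivially, so it has infinite codimension.

\begin{proof}[Proof of Theorem \ref{ThNil}(b),(c) assuming Proposition \ref{PrHeis}]
If the flow is singular, then \eqref{CharFn} and property (c) give the classical CLT with variance $\sigma^2(H)$. Conversely, suppose that the classical CLT holds. Applying \eqref{CharFn} to $H(x,y)=\phi(y)$, we find that the characteristic function of $I_N(\phi)/\sqrt N$ converges to $e^{-a\xi^2}$ for some real $a$. Necessarily $a\geq0$. By property (d) the flow is singular. This proves part (c) of the theorem. Together with \eqref{Defect}, it shows that for Heisenberg fibers the classical CLT never holds with variance $\GK$ for all observables.

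If $Y$ is a torus, then $\tH$ is a smooth coboundary for the Diophantine flow, so $I_N(\tH)$ is bounded. Theorem \ref{ThDrift} then gives the CLT with $\sigma^2=\GK$. If $Y$ is not a torus, divide $\fn$ by a rational hyperplane of $\fn_2$ containing $\fn_3$. Then divide the result by a rational complement of its commutator in its center. What remains is a Heisenberg algebra, so $Y$ has a Heisenberg manifold as a factor. The factor flow is Diophantine, because its torus is a quotient of the original one. The CLT with variance $\GK$ fails for the corresponding smooth factor of $F$, and hence for $F$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{ThNoCLT} and \ref{ThGK} assuming Proposition \ref{PrHeis} and Lemma \ref{LmDir}]
Take the base \eqref{Base} and one of the two flows of Lemma \ref{LmDir}. The map $F$ is analytic and preserves volume. The derivatives of $F^{\pm n}$ along $Y$ grow at most linearly in $n$, so $F$ is partially hyperbolic with center bundle $TY$. Its mixing properties are given by Theorem \ref{ThNil}(a). In both cases consider the analytic observable
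$$H^*(x,y)=\int_0^{\tau(x)}\phi^{(1)}(G_ty)\d t,\qquad\text{for which}\qquad
S_N(H^*)(x,y)=I_{\tau_N(x)}(\phi^{(1)})(y).$$
We have $\tau_N/N\to1$ almost everywhere, $|\tau_N|\leq CN$, and $\|I_T(\phi^{(1)})\|_{L^2}^2\leq C|T|$. By dominated convergence, $\GK(H^*)=D(\phi^{(1)})=1$. The only nonzero components of $H^*$ are those with $m=\pm1$. So by \eqref{CorFiber} and Lemma \ref{LmNil}, its correlations with analytic functions decay exponentially.

Suppose that the flow is \eqref{Fiber}. Property (b) gives $\sup|S_N(H^*)|\leq C\sqrt N$, which proves Theorem \ref{ThNoCLT}(c). Let $H\notin\cK$, and assume that $(S_{N_j}-a_j)/b_j$ converges to a standard normal variable. The variables $I_{N_j}(\tH)/\sqrt{N_j}$ are uniformly bounded. Along a subsequence they converge in law to a bounded variable $\Theta$ of variance $D(\tH)>0$. By \eqref{CharFn}, $S_{N_j}/\sqrt{N_j}$ then converges to $\sigma\cN+\Theta$, where $\cN$ is standard normal and independent of $\Theta$. This limit is nondegenerate, so it is normal by the convergence of types theorem. Cram\'er's theorem states that independent summands of a normal variable are normal or constant \cite[XV.8]{Fel71}. Since $\Theta$ is bounded and not constant, we have a contradiction. This proves Theorem \ref{ThNoCLT}(b).

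Suppose now that the flow is the singular one. We have seen that the classical CLT holds with variance $\sigma^2(H)$, and by \eqref{Defect} this is less than $\GK(H)$ for $H\notin\cK$. For $H=\tau-1$ we have $\tH=0$, so $\sigma^2(H)=\varsigma^2>0$. Finally, property (c) and Fubini's theorem show that $S_N(H^*)/\sqrt N\to0$ in probability, so $\sigma^2(H^*)=0$.
\end{proof}

\subsection{Property (a)}
The component $\phi_0$ is a smooth function of zero mean on $\T^{2d}$. It is a smooth coboundary for the Diophantine linear flow, so $I_T(\phi_0)$ is uniformly bounded. Hence in the rest of the proof of Proposition \ref{PrHeis} we may assume that $\phi_0=0$. We also allow complex valued functions.

By Lemma \ref{LmNil}, the function $\rho_\phi(t)=\langle\phi\circ G_t,\phi\rangle$ satisfies $\|\rho_\phi\|_{L^1(\R)}\leq C\|\phi\|_{C^r}^2$ for some $r$. It follows that $D(\phi)=\int_\R\rho_\phi(t)\d t$, that $D$ is continuous, and that
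\begin{equation}
\label{Bessel}
\Big\|\int\chi(t)\,\phi\circ G_t\d t\Big\|_{L^2(\nu)}\leq C\|\phi\|_{C^r}\|\chi\|_{L^2(\R)}
\end{equation}
for compactly supported $\chi$.

Let $m\geq1$. Analytic functions are dense in $L^2(\nu)$, and the projection to $\cH_m$ preserves analyticity. So there is a nonzero analytic $\phi\in\cH_m$. Let $\psi(y)=\phi((h\alpha',0)y)$. The commutation rule
\begin{equation}
\label{CCR}
(v,0)(v',0)=(0,\omega(v,v'))\,(v',0)(v,0)
\end{equation}
gives $\rho_\psi(t)=e^{-2\pi imht}\rho_\phi(t)$. The Fourier transform of $\rho_\phi$ does not vanish identically, so $D(\psi)>0$ for some $h$. Different spaces $\cH_m$ are orthogonal for $D$, and $\bar\psi\in\cH_{-m}$. Therefore we can take for $\phi^{(m)}$ a multiple of $\psi+\bar\psi$.

\subsection{Property (b)}
Let $\partial_v$ and $\partial_z$ be the derivatives along the actions of $(tv,0)$ and $(0,t)$ on $Y$. They preserve the condition $\phi_0=0$, and by \eqref{CCR},
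\begin{equation}
\label{Shear}
\partial_v(\phi\circ G_t)=\left(\partial_v\phi+t\,\omega(\alpha,v)\,\partial_z\phi\right)\circ G_t .
\end{equation}
Consider the boxes $\cB_T(\delta)=\{(v,z):|v|_T\leq\delta,\ |z|\leq\delta\}$. The map
$$a_T(s\alpha+s'\alpha'+w,z)=(Ts\alpha+T^{-1}s'\alpha'+w,z)$$
is a group automorphism which preserves the Haar measure $\mathrm{d}v\d z$ and sends $\cB_1(\delta)$ onto $\cB_T(\delta)$. In particular, the volume of $\cB_T(\delta)$ is $c\,\delta^{2d+1}$, with $c$ independent of $T$.

\begin{lemma}
\label{LmInj}
If $2\delta<\min(\eta(T),1)$, then for each $y\in Y$ the map $g\mapsto gy$ is injective and measure preserving on $\cB_T(\delta)$.
\end{lemma}

\begin{proof}
If $(v,z)y=(v',z')y$, then $v-v'\in\Z^{2d}$ and $|v-v'|_T<\eta(T)$, so $v=v'$. Then $z-z'\in\Z$, so $z=z'$. The measure is preserved because $\Gamma$ has covolume one.
\end{proof}

Assume that the flow has bounded type, and fix $\delta>0$ for which Lemma \ref{LmInj} applies for all $T\geq1$. For $\chi\in C_c^\infty(\R)$ and $L\geq1$ let $J[\chi,\phi]=\int\chi(t/L)\,\phi\circ G_t\d t$. We claim that
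\begin{equation}
\label{Smooth}
\sup_Y|J[\chi,\phi]|\leq C(\chi,\phi)\sqrt L .
\end{equation}
Indeed, for $w$ in a basis of $E$, \eqref{Shear} gives
\begin{align*}
L\partial_\alpha J[\chi,\phi]&=-J[\chi',\phi],&
L^{-1}\partial_{\alpha'}J[\chi,\phi]&=L^{-1}J[\chi,\partial_{\alpha'}\phi]+J[t\chi(t),\partial_z\phi],\\
\partial_wJ[\chi,\phi]&=J[\chi,\partial_w\phi],&
\partial_zJ[\chi,\phi]&=J[\chi,\partial_z\phi].
\end{align*}
By \eqref{Bessel}, any fixed product of the operators $L\partial_\alpha$, $L^{-1}\partial_{\alpha'}$, $\partial_w$, $\partial_z$ maps $J[\chi,\phi]$ to a function of $L^2$ norm $O(\sqrt L)$. Under the map $g\mapsto a_L(g)y$, these operators correspond to a fixed frame of right invariant vector fields on the group. Hence, by Lemma \ref{LmInj}, the function $g\mapsto J[\chi,\phi](a_L(g)y)$ has norm $O(\sqrt L)$ in the Sobolev space of order $d+1$ on the fixed box $\cB_1(\delta)$, uniformly in $y$. This box has dimension $2d+1$, so the Sobolev inequality gives \eqref{Smooth}.

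Let $\psi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\chi_0(t)=\psi(t)-\psi(t-1)$ and $\chi_1(t)=\psi(2t)-\psi(t)$. For $T\geq1$ let $L_j=2^{-j}T$, and choose $k$ with $1\leq L_k<2$. The function
$$\psi\Big(\frac t{L_k}\Big)-\psi\Big(\frac{t-T}{L_k}\Big)=
\chi_0\Big(\frac tT\Big)+\sum_{j=0}^{k-1}\left[\chi_1\Big(\frac t{L_j}\Big)-\chi_1\Big(\frac{t-T}{L_j}\Big)\right]$$
is within distance $4$ in $L^1(\R)$ of the indicator of $[0,T]$. Translating a cutoff by $T$ composes the integral with $G_T$ and does not change its supremum. So \eqref{Smooth} yields
$$\sup_Y|I_T(\phi)|\leq4\sup|\phi|+C\sum_{j=0}^k\sqrt{L_j}\leq C_\phi\sqrt T.$$
The case $|T|\leq1$ is trivial, and $I_{-T}(\phi)=-I_T(\phi)\circ G_{-T}$. This proves (b).

\subsection{Property (c)}
Put $J_T=I_T(\phi)/\sqrt T$. The next lemma needs no assumption on $\eta$.

\begin{lemma}
\label{LmMod}
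If $T\geq1$, $\delta\leq1$ and $g\in\cB_T(\delta)$, then $\|J_T(g\,\cdot)-J_T\|_{L^2}\leq C_\phi\sqrt\delta$.
\end{lemma}

\begin{proof}
Write $g=(s\alpha,0)(s'\alpha',0)(w,0)(0,z)$, where $|s|\leq\delta T$, $|s'|\leq\delta/T$, $|w|\leq\delta$ and $|z|\leq2\delta$. Since $\nu$ is invariant, it is enough to treat the four factors separately. The first shifts the interval of integration by $s$, so by \eqref{Bessel} it contributes $O(\sqrt{|s|/T})$. Each of the others contributes $O(\delta)$, because \eqref{Shear} and \eqref{Bessel} give $\|\partial_{\alpha'}J_T\|_{L^2}\leq CT$, $\|\partial_wJ_T\|_{L^2}\leq C|w|$ and $\|\partial_zJ_T\|_{L^2}\leq C$.
\end{proof}

Assume that the flow is singular. The series $\sum_m\phi_m$ converges in $C^r$, so by \eqref{Bessel} it suffices to consider $\phi\in\cH_m$ with $m\neq0$. Then $J_T\in\cH_m$ as well. For large $T$ choose $(\ell,z_\ell)\in\Gamma$ with $|\ell|_T=\eta(T)\leq1$. If $y=(v,z)\Gamma$, then \eqref{CCR} gives $(\ell,0)y=(0,\omega(\ell,v)-z_\ell)y$. Hence
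$$J_T((\ell,0)y)=e^{2\pi i\vartheta(y)}J_T(y),\qquad\text{where}\quad \vartheta(y)=m\left(\omega(\ell,v)-z_\ell\right)\bmod1 .$$
Since $m\,\omega(\ell,\cdot)$ is a nonzero integral linear form, $\vartheta$ is uniformly distributed on the circle. Lemma \ref{LmMod} shows that $\|(e^{2\pi i\vartheta}-1)J_T\|_{L^2}^2\leq C\eta(T)$. Therefore, for $0<\eps<1$,
$$\nu(|J_T|>\eps)\leq\nu\left(|e^{2\pi i\vartheta}-1|<\eps\right)+C\eps^{-4}\eta(T)\leq\eps+C\eps^{-4}\eta(T).$$
This proves (c).

\subsection{Property (d)}
We show that the ergodic integrals are too regular, as functions on a manifold of dimension $2d+1$, to produce many independent Gaussians.

If the flow is not singular, there are $\eta_0>0$ and integers $N_j\to\infty$ with $\eta(N_j)\geq\eta_0$. Here we use that $\eta(\lfloor T\rfloor)\geq\eta(T)/2$. Let $K=4d+3$ and
$$\Psi_j=N_j^{-1/2}\left(I_{N_j}(\phi^{(1)}),\dots,I_{N_j}(\phi^{(K)})\right):\ Y\to\R^K .$$
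These vectors are centered, and their covariance matrices tend to the identity. Passing to a subsequence, we may assume that $\Psi_j$ converges in law to a vector $\cG$. Suppose that (d) fails. Then every linear functional of $\cG$ is normal, so $\cG$ is Gaussian.

Let $0<2\delta<\min(\eta_0,1)$, and let $\Psi_j^\delta(y)$ be the average of $\Psi_j(gy)$ over $g\in\cB_{N_j}(\delta)$. Lemma \ref{LmMod} gives $\|\Psi_j-\Psi_j^\delta\|_{L^2}\leq C\sqrt\delta$. Lemma \ref{LmInj} and the Cauchy--Schwarz inequality give $\sup|\Psi_j^\delta|\leq C\delta^{-d-1/2}$. Both bounds are uniform in $j$, so the family $|\Psi_j|^2$ is uniformly integrable. Consequently $\cG$ is a standard Gaussian vector.

By Lemma \ref{LmMod} and Chebyshev's inequality, there is $C_1$ such that for each $g\in\cB_{N_j}(\delta)$ we have $|\Psi_j(gy)-\Psi_j(y)|\leq C_1\sqrt\delta$ on a set of measure at least $\frac12$. Integrating over $g$ and using Lemma \ref{LmInj}, we find
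$$(\nu\times\nu)\left\{(y,y'):\ |\Psi_j(y')-\Psi_j(y)|\leq C_1\sqrt\delta\right\}\geq c\,\delta^{2d+1}.$$
The condition is closed, so the bound passes to the limit. Thus two independent copies of $\cG$ are within distance $C_1\sqrt\delta$ with probability at least $c\,\delta^{2d+1}$. For standard Gaussian vectors in $\R^K$ this probability is $O(\delta^{K/2})$. Since $K/2>2d+1$, we get a contradiction as $\delta\to0$. The proof of Proposition \ref{PrHeis} is complete. \qed

\subsection{Proof of Lemma \ref{LmDir}}
For the flow \eqref{Fiber} the vector $\alpha$ is Diophantine, and $|\omega(\alpha,\ell)|=2|\ell_2-\sqrt2\ell_1|\geq c/|\ell|$ for all $\ell\in\Z^2\setminus\{0\}$. Write $\ell=s\alpha+s'\alpha'$, so that $s'=\omega(\alpha,\ell)$. For $T\geq1$ we have $|\ell|\leq CT|\ell|_T$ and $|s'|\leq|\ell|_T/T$. Hence $|\ell|_T^2\geq c/C$, and the flow has bounded type.

For $d=2$ we identify $\R^4$ with the quaternions and take $\omega(v,v')=2\langle\bi v,v'\rangle$ and $\Gamma=\Z^4\times\Z$. Note that $\omega(v,\bj v)=\omega(v,\bk v)=0$ for all $v$. Define $\ell_n\in\Z^4$ and $q_n=|\ell_n|$ by
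$$\ell_0=2,\qquad
\ell_{n+1}=\begin{cases}(q_n^2+\bj)\,\ell_n,& n\text{ even},\\ (q_n^2+\bk)\,\ell_n,& n\text{ odd}.\end{cases}$$
Then $\omega(\ell_{n+1},\ell_n)=0$ and $q_n^3\leq q_{n+1}\leq2q_n^3$. The angle between $\ell_n$ and $\ell_{n+1}$ is at most $q_n^{-2}$. So $\ell_n/q_n$ converges to a unit vector $\alpha$, and
\begin{equation}
\label{Approx}
|\ell_n-q_n\alpha|\leq\frac2{q_n},\qquad
|\omega(\alpha,\ell_n)|=\Big|\omega\Big(\alpha-\frac{\ell_{n+1}}{q_{n+1}},\ell_n\Big)\Big|\leq\frac{4q_n}{q_{n+1}^2}.
\end{equation}
For $q_n^{3/2}\leq T\leq q_{n+1}^{3/2}$ it follows that
$$\eta(T)\leq|\ell_n|_T\leq C\max\Big(\frac{q_n}T,\ \frac{Tq_n}{q_{n+1}^2},\ \frac1{q_n}\Big)\leq Cq_n^{-1/2}.$$
Thus the nilflow with frequency $\alpha$ is singular.

It remains to check that $\alpha$ is Diophantine. Let $n$ be even, $a=q_n^2$ and $a'=q_{n+1}^2$. The real span of $\ell_n,\dots,\ell_{n+3}$, multiplied on the right by $\ell_n^{-1}$, is spanned by
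$$1,\qquad\bj,\qquad\bk(a+\bj)=-\bi+a\bk,\qquad\bj(a'+\bk)(a+\bj)=-a'+aa'\bj+a\bi+\bk .$$
These four quaternions are independent, so $\ell_n,\dots,\ell_{n+3}$ is a basis of $\R^4$. Given $m\in\Z^4\setminus\{0\}$, take the least even $n$ with $q_n\geq4|m|$. Then $n\geq 2$ and $q_{n-2}<4|m|$, so $q_{n+3}\leq C|m|^{243}$. For some $j\in\{n,\dots,n+3\}$ the integer $\langle m,\ell_j\rangle$ is nonzero. By \eqref{Approx},
$$q_j|\langle m,\alpha\rangle|\geq1-\frac{2|m|}{q_j}\geq\frac12 .$$
Hence $|\langle m,\alpha\rangle|\geq c|m|^{-243}$. \qed

\section{Zero drift}

We finish with the proof of Corollary \ref{CrKS}. The sequence $\rho(z)=\zeta(H\cdot H\circ F^z)$ is summable, so the local limit theorem for the simple random walk gives
$$\sqrt n\,\left(\E\rho(s_n)+\E\rho(s_{n+1})\right)\to\sqrt{2/\pi}\;\GK(H).$$
Since $\E R_N^2=\sum_{|n|<N}(N-|n|)\,\E\rho(s_{|n|})$, the variance has the stated asymptotics.

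Let $\fl(z)$ be the number of $n\in[0,N)$ with $s_n=z$, so that $R_N=\sum_z\fl(z)H(F^zp)$. Fix $\eps>0$, and let $h=\lceil\eps\sqrt N\rceil$ and $\bar\fl(z)=h^{-1}\sum_{j=0}^{h-1}\fl(z-j)$. Then
$$\bar R_N:=\sum_z\bar\fl(z)H(F^zp)=\frac1h\sum_z\fl(z)S_h(F^zp).$$
The sequence $S_h/\sqrt h$ is bounded in $L^2$ and tends to zero in probability, so $\|S_h\|_{L^1}=o(\sqrt h)$. Therefore $\E|\bar R_N|\leq Nh^{-1}\|S_h\|_{L^1}=o(N^{3/4})$.

For $0<|t|\leq\pi$ we have
$$\E\Big|\sum_{n<N}e^{its_n}\Big|^2=\sum_{n,n'<N}(\cos t)^{|n-n'|}\leq\frac{CN}{t^2}.$$
By Parseval's identity, for $j\geq0$,
$$\E\sum_z\left(\fl(z)-\fl(z-j)\right)^2\leq CN\int_{-\pi}^\pi\frac{|1-e^{ijt}|^2}{t^2}\d t\leq CNj .$$
Using the summability of $\rho$ once more, we get
$$\E(R_N-\bar R_N)^2\leq C\,\E\sum_z\left(\fl(z)-\bar\fl(z)\right)^2\leq CNh .$$
Thus $\limsup_{N\to\infty}N^{-3/4}\E|R_N|\leq C\sqrt\eps$. Since $\eps$ is arbitrary, the corollary follows. \qed

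\end{document}
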